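\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problemA}{Problem (A)}
\newtheorem*{problemB}{Problem (B)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ez}{\mathbf{e}_3}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Phase transitions and the sign of the mass]{Minimizing phase transitions and the sign of the mass in asymptotically flat three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an asymptotically flat 3-manifold of positive ADM mass carries no non-constant minimizer of the Allen--Cahn energy, while one of negative mass carries minimizers with every asymptotic direction. In particular, $\R^3$ is the only such manifold of non-negative scalar curvature with a minimizing phase transition. This is the diffuse-interface form of Schoen's conjecture on area-minimizing surfaces. The results hold for all decay rates $\tau>1/2$ and for interfaces of any width.
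\end{abstract}

\maketitle

\section{Introduction}

The Allen--Cahn energy
\[
E_g(u)=\int\Big(\frac12|\nabla u|_g^2+W(u)\Big)\,dV_g
\]
describes a medium with two pure phases $u=\pm1$, the zeros of a double-well potential $W$. At large scales its minimizers resemble area-minimizing hypersurfaces, so their existence on a complete manifold depends on the geometry at infinity. We study this dependence for the spaces that describe isolated systems in general relativity.

\begin{problemA}
Which asymptotically flat 3-manifolds carry a non-constant minimizer of the Allen--Cahn energy?
\end{problemA}

A \textsl{minimizer} is a function whose energy cannot be lowered by a compactly supported change. Our asymptotically flat manifolds have one end and no boundary.

In $\R^n$ the corresponding question is a form of De Giorgi's conjecture. Savin \cite{Sav09} proved that the level sets of minimizers are hyperplanes when $n\le7$; see \cite{AC00} for earlier work in dimension three. On curved spaces there are splitting theorems under non-negative Ricci curvature \cite{FMV13}, and existence theorems in hyperbolic space \cite{PP11} and in periodic media \cite{Val04}. None of these applies to a non-flat asymptotically flat manifold. The closest earlier work concerns the sharp-interface question raised by Schoen.

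\begin{problemB}
Is $\R^3$ the only asymptotically flat 3-manifold of non-negative scalar curvature that contains a non-compact area-minimizing boundary?
\end{problemB}

Chodosh and Eichmair answered Problem (B) affirmatively \cite{CCE16}. Minimality cannot be relaxed to stability, because there are examples of positive mass that are flat on a half-space \cite{CS16}. The statement also fails in higher dimensions \cite{EK23,HSY26}. We have not seen Problem (A) formulated in print, and we know of no earlier answer to it, even for Schwarzschild asymptotics.

Our first result says that positive mass is an obstruction. It is local to the end and needs no sign condition on the curvature.

\begin{theorem}\label{thm:pos}
On an asymptotically flat end of dimension three and positive mass, every minimizer has finite energy near infinity and converges there to $1$ or to $-1$. On an asymptotically flat 3-manifold of positive mass, the only minimizers are the constants $\pm1$.
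\end{theorem}

Negative mass has the opposite effect.

\begin{theorem}\label{thm:neg}
Let $(M,g)$ be an asymptotically flat 3-manifold of negative mass, and let $\nu\in\R^3$ be a unit vector. Then there is a minimizer $u$ on $M$ such that, in the chart at infinity, $u(rx)\to\sgn(x\cdot\nu)$ as $r\to\infty$, locally uniformly in $\{x\cdot\nu\neq0\}$.
\end{theorem}

When the mass is zero both behaviours occur (Remark \ref{rem:zero}), and we give no general criterion in that case. Under the usual energy condition, however, the answer to Problem (A) is complete.

\begin{corollary}\label{cor:rig}
If an asymptotically flat 3-manifold of non-negative scalar curvature carries a non-constant minimizer $u$, then it is isometric to $\R^3$ and the level sets of $u$ are parallel planes.
\end{corollary}

These statements hold for every potential $W$ as in Definition \ref{def:min}, and so for $\varepsilon^{-2}W$ with any $\varepsilon>0$. In particular the interface need not be thin. Two difficulties separate the problem from Problem (B).
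\begin{enumerate}
\item Where the metric varies on the scale of the interface, $u$ need not resemble a surface. The Gauss--Bonnet argument of \cite{SY79,CCE16}, through which the scalar curvature enters, is then unavailable.
\item At scale $r$ the metric changes the energy by as much as $r^{2-\tau}$, whereas the mass accounts only for a term of order $r$. For $\tau$ close to $1/2$ one needs a precise rate of flatness to detect it.
\end{enumerate}

We deal with the first point by translating the whole interface a large distance $h$ to either side. The two changes of energy add up to $-c\,mh+o(h)$, where $m$ is the mass and $c>0$. Pairs of opposite translations with a logarithmic cut-off go back to Pfister \cite{Pfi81}, and were applied to minimizers by Savin and Valdinoci \cite{SV13}. For the second point we prove that the excess of $u$ in a ball of radius $r$ is $O(r)$. This follows De Giorgi's method of harmonic comparison; a decay theorem for the Euclidean Allen--Cahn equation was proved by Wang \cite{Wan17}. Theorem \ref{thm:neg} adapts the trapping argument of Schoen and Yau \cite{SY79} to general asymptotics and diffuse interfaces. That positive mass can replace non-negative scalar curvature was shown for the isoperimetric problem by Yu \cite{Yu23}.

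\section{Definitions and notations}

\begin{definition}\label{def:AF}
An asymptotically flat end is the exterior of a closed ball in $\R^3$ with a smooth metric $g_{ij}=\delta_{ij}+\sigma_{ij}$ whose scalar curvature is integrable and which satisfies
\[
|\sigma|+|x||\partial\sigma|+|x|^2|\partial^2\sigma|\le C|x|^{-\tau}
\]
for some $\tau>1/2$. We may and do assume $\tau<1$. Its mass is
\[
m=\frac1{16\pi}\lim_{r\to\infty}\int_{|x|=r}(\partial_j\sigma_{ij}-\partial_i\sigma_{jj})\frac{x_i}{|x|}.
\]
An asymptotically flat 3-manifold is a complete, connected, orientable manifold without boundary that is the union of a compact set and one such end.
\end{definition}

\begin{definition}\label{def:min}
Fix $W\in C^\infty(\R)$ with $W\geq 0$, vanishing exactly at $\pm1$, and with $W''(\pm1)>0$. A minimizer on an open set $U$ is a function $u\in H^1_{loc}(U;[-1,1])$ such that $E_g(u;K)\le E_g(v;K)$ whenever $K\subset U$ is compact and $v\in H^1_{loc}(U)$ equals $u$ outside $K$.
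\end{definition}

Minimizers are smooth and solve $\Delta_gu=W'(u)$. Let $\Psi$ be the primitive of $\sqrt{2W}$ on $[-1,1]$ with $\Psi(1)=-\Psi(-1)=:\kappa$. Let $q$ solve $q'=\sqrt{2W(q)}$ with $q(0)=0$. Then $q''=W'(q)$, $\int_\R W(q)=\kappa$, and $q\to\pm1$ exponentially together with its derivatives. For $s,t\in[-1,1]$,
\begin{equation}\label{eq:W}
|s-t|^2\le C|\Psi(s)-\Psi(t)|,\qquad \kappa\mp\Psi(t)\le CW(t)\ \text{ if }\pm t\ge-\tfrac12 .
\end{equation}

We use the following two classical theorems. The first is needed only for Corollary \ref{cor:rig}.

\begin{theorem}\cite{SY79,Wit81,Bar86}\label{thm:PMT}
An asymptotically flat 3-manifold of non-negative scalar curvature has positive mass unless it is isometric to $\R^3$.
\end{theorem}

Put $\mu_\varepsilon(v)=(\frac\varepsilon2|\nabla v|^2+\frac1\varepsilon W(v))\,dx$. Let $P$ denote Euclidean perimeter, and let $\chi_\Omega$ equal $1$ on $\Omega$ and $-1$ elsewhere.

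\begin{theorem}\cite{Mod87,Ste88}\label{thm:MM}
Let $B\subset\R^3$ be an open ball and $\varepsilon_j\to0$.
\begin{enumerate}
\item[(a)] If $v_j:B\to[-1,1]$ and $\sup_j\mu_{\varepsilon_j}(v_j)(B)<\infty$, then a subsequence converges in $L^1$ to some $\chi_\Omega$. Along it, $\liminf\mu_{\varepsilon_j}(v_j)(U)\ge2\kappa P(\Omega;U)$ for all open $U\subset B$.
\item[(b)] If $P(\Omega;B)<\infty$, there are $v_j:B\to[-1,1]$ converging to $\chi_\Omega$ in $L^1$ with $\mu_{\varepsilon_j}(v_j)(B)\to2\kappa P(\Omega;B)$.
\end{enumerate}
\end{theorem}

By (a), the measures in (b) converge weakly to $2\kappa P(\Omega;\cdot)$. We also use that a non-trivial set minimizing perimeter in all of $\R^3$ is a half-space \cite[Chapter 17]{Giu84}.

\medskip
\noindent\textbf{Notations.} We write $x=(x',x_3)$ and $\jp{x}=(1+|x|^2)^{1/2}$. The gradient in $x'$ is $\nabla'$, and $\D_r\subset\R^2$ is the disc of radius $r$. Norms, balls and integrals are Euclidean unless $g$ is indicated. Constants $c,C>0$ never depend on the large parameters $r,h,R$.

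Fix $r_1$ so that $\{|x|\geq r_1\}$ lies in the end, and extend $g$ from that set to a smooth metric $\delta+\sigma$ on $\R^3$. The energy density of the extension with respect to $dx$ is
\[
e_g(v)=e(v)+\tfrac12A(\nabla v,\nabla v)+b\,W(v),\qquad e(v)=\tfrac12|\nabla v|^2+W(v),
\]
where $A=\sqrt{\det g}\,g^{-1}-I$ and $b=\sqrt{\det g}-1$. The densities $e_g$ and $e$ are uniformly comparable. Set
\[
k=\tfrac12(A_{33}+b),\qquad p=\sigma_{11}+\sigma_{22},\qquad F=\tfrac12\partial_3p-\partial_1\sigma_{13}-\partial_2\sigma_{23}.
\]
For $j\le2$, the $j$-th derivatives of $A$, $b$ and $k$ are $O(\jp{x}^{-\tau-j})$, and those of $k-p/2$ are $O(\jp{x}^{-2\tau-j})$. For a vector $\xi$, the \textsl{excess density} is
\begin{equation}\label{eq:X}
X_\xi(v)=\tfrac12\big|\nabla v-\sqrt{2W(v)}\,\xi\big|^2=e(v)+(|\xi|^2-1)W(v)-\xi\cdot\nabla\Psi(v).
\end{equation}
We abbreviate $X=X_{\ez}$. By the triangle inequality,
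\begin{equation}\label{eq:tri}
X_\xi\le2X_{\xi'}+2W|\xi-\xi'|^2,\qquad W|\xi-\xi'|^2\le2X_\xi+2X_{\xi'}.
\end{equation}

The mass enters both proofs through the next computation.

\begin{lemma}\label{lem:mass}
The function $S=\partial_i\partial_j\sigma_{ij}-\partial_i\partial_i\sigma_{jj}$ is integrable and $\int_{\R^3}S=16\pi m$. For every $t$,
\[
\int_{\{x_3=t\}}\partial_3^2p=2\int_{\{x_3=t\}}\partial_3F=-\int_{\{x_3=t\}}S.
\]
\end{lemma}

\begin{proof}
The function $S$ differs from the scalar curvature by $O(\jp{x}^{-2-2\tau})$, so it is integrable. The divergence theorem gives its integral. Both $S+\partial_3^2p$ and $2\partial_3F-\partial_3^2p$ have the form $\partial_1V_1+\partial_2V_2$ with $V=O(\jp{x}^{-1-\tau})$. Hence they integrate to zero on horizontal planes.
\end{proof}

We collect some elementary inequalities.

\begin{lemma}\label{lem:elem}
Let $u,v\in H^1_{loc}$ take values in $[-1,1]$.
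\begin{enumerate}
\item[(a)] With all densities evaluated at $v$, we have $X\le2e$, $e\le2X+3W$ and $(\partial_3\Psi(v))_-\le X/2$. Both $|\nabla'\Psi(v)|$ and $|\partial_3\Psi(v)-2W|$ are at most $2\sqrt{WX}$.
\item[(b)] For every matrix $\tilde A$ and number $\tilde b$,
\[
\big|\tfrac12\tilde A(\nabla v,\nabla v)+\tilde b\,W(v)-\tfrac12(\tilde A_{33}+\tilde b)\,\partial_3\Psi(v)\big|\le C(|\tilde A|+|\tilde b|)\sqrt{e(v)X(v)}.
\]
\item[(c)] If $0\le\zeta\le1$ and $|\nabla\zeta|\le1$, then
\[
e(u+\zeta(v-u))\le C\big(e(u)+e(v)+|u-v|^2\big).
\]
\item[(d)] If $\psi$ has compact support and is Lipschitz in $x'$, then for all $y\in\R^3$
\[
(1-\tau)\int\jp{x-y}^{-1-\tau}|\psi|\le\int\jp{x-y}^{-\tau}|\nabla'\psi|.
\]
\item[(e)] If $\phi:[-r,r]\to[-\kappa,\kappa]$ is Lipschitz and $\int(\phi')_-<\kappa$, then for some $t\in[-r,r]$
\[
\int_{-r}^r|\phi(s)-\kappa\sgn(s-t)|\,ds\le3\int_{-r}^r(\kappa-|\phi|).
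\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), write $\nabla v=\sqrt{2W}\,\ez+Z$ with $|Z|^2=2X$ and expand. Part (c) holds because $\sqrt W$ is Lipschitz on $[-1,1]$. For (d), take $y=0$ and integrate $|\psi|$ against the divergence of $(x',0)\jp{x}^{-1-\tau}$, which is at least $(1-\tau)\jp{x}^{-1-\tau}$. For (e), let $t=\inf\{\phi>\kappa/2\}$, with $t=r$ if this set is empty. Then $\phi\le\kappa/2$ to the left of $t$ and $\phi\ge-\kappa/2$ to the right, so the inequality holds pointwise.
\end{proof}

\section{Proof of the main statements}

We treat positive mass in Section \ref{sec:pos} and negative mass in Section \ref{sec:neg}. The lemmata of Section \ref{sec:pos} do not use the sign of the mass. In particular, Lemma \ref{lem:flat} describes the behaviour at infinity of any minimizer of infinite energy on any asymptotically flat end.

\subsection{The proof for positive mass}\label{sec:pos}

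Let $u$ be a minimizer on an asymptotically flat end. Extend its restriction to $\{|x|\ge r_1\}$ to a smooth function $u:\R^3\to[-1,1]$. By interior estimates, $\nabla u$ is bounded. In this subsection $g$ is the extended metric on $\R^3$.

\begin{lemma}\label{lem:almost}
There is $C_0$ such that
\begin{equation}\label{eq:almost}
\int_Ke_g(u)\le\int_Ke_g(v)+C_0
\end{equation}
whenever $v\in H^1_{loc}(\R^3;[-1,1])$ equals $u$ outside the compact set $K$.
\end{lemma}

\begin{proof}
We may assume $K\supset B_{r_1+3}$. Replace $v$ in $B_{r_1+3}$ by a function of least energy with the same trace. Then $|\nabla v|\le C$ on $B_{r_1+2}$. Take a cut-off $\zeta$ that vanishes on $B_{r_1+1}$ and equals $1$ outside $B_{r_1+2}$. The function $u+\zeta(v-u)$ is a competitor for $u$ in the end. It equals $v$ outside $B_{r_1+2}$ and has bounded energy inside.
\end{proof}

The next lemma is a density estimate of the kind introduced in \cite{CC95}.

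\begin{lemma}\label{lem:dens}
There are $\varepsilon_0,C_1>0$ such that, for all $y\in\R^3$ and $r\ge2$:
\begin{enumerate}
\item[(a)] $\int_{B_r(y)}e(u)\le Cr^2$;
\item[(b)] if $\int_{B_{2r}(y)}e(u)\le\varepsilon_0r^2$, then $\int_{B_r(y)}e(u)\le C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), join $u$ to the constant $1$ across a shell of width one and apply \eqref{eq:almost}.

For (b), let $T(s)=\int_{B_s(y)}e(u)$ for $s\ge2$. By the coarea formula on $\partial B_s(y)$, there is a regular value $t\in(-\frac12,\frac12)$ whose level curve has length at most $CT'(s)$. By the isoperimetric inequality on the sphere, one side of this curve has area at most $CT'(s)^2$. On the other side, \eqref{eq:W} gives $|u-\iota|^2\le CW(u)$ for a suitable $\iota\in\{\pm1\}$. Interpolate radially between $u|_{\partial B_s(y)}$ and $\iota$ across a shell of width one. Then \eqref{eq:almost} yields
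\[
T(s)\le C\big(1+T'(s)+T'(s)^2\big).
\]
If $T(r)>C_1$ and $C_1$ is large, it follows that $T'\ge c\sqrt T$ on $[r,2r]$. Thus $T(2r)\ge c^2r^2/4$.
\end{proof}

Summing (a) over dyadic shells gives, for $r\geq 1$,
\begin{equation}\label{eq:weight}
\int_{B_r(y)}\jp{x-y}^{-2\tau}e(u)\le Cr^{2-2\tau}.
\end{equation}

\textsl{In the next three lemmata we assume that $u$ has infinite energy.} By Lemma \ref{lem:dens}(b), we then have
\begin{equation}\label{eq:lower}
\int_{B_r}e(u)\ge cr^2\quad\text{for all large } r.
\end{equation}

\begin{lemma}\label{lem:blow}
Every sequence $r_j\to\infty$ has a subsequence along which, for some unit vector $\nu$, the functions $u_j=u(r_j\,\cdot)$ converge to $\sgn(x\cdot\nu)$ in $L^1_{loc}$. Moreover, the measures $\mu_{1/r_j}(u_j)$ converge weakly to $2\kappa$ times the area measure of $\nu^\perp$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:dens}(a) and Theorem \ref{thm:MM}, we may assume that $u_j\to\chi_\Omega$ and $\mu_{1/r_j}(u_j)\rightharpoonup\mu\ge2\kappa P(\Omega;\cdot)$. Fix $s>0$ with $P(\Omega;\partial B_s)=0$, and let $s'>s$. Let $\Omega'$ be a set of locally finite perimeter that agrees with $\Omega$ outside a compact subset of $B_s$. Take $v_j\to\chi_{\Omega'}$ in $B_{2s'}$ as in Theorem \ref{thm:MM}(b), and set $\tilde v_j=v_j(\cdot/r_j)$.

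The region $B_{s'r_j}\setminus B_{sr_j}$ consists of about $(s'-s)r_j$ shells of width one. On one of them,
\[
\int \big(e(u)+e(\tilde v_j)+|u-\tilde v_j|^2\big)=o(r_j^2).
\]
Join $\tilde v_j$ to $u$ across that shell, using Lemma \ref{lem:elem}(c), and apply \eqref{eq:almost}. The rescaled metrics converge uniformly away from the origin, and the limit measures do not charge the origin. So we may replace $e_g$ by $e$ in the limit. Letting $s'\downarrow s$, we obtain
\[
2\kappa P(\Omega;B_s)\le\mu(B_s)\le2\kappa P(\Omega';B_s).
\]
Hence $\Omega$ minimizes perimeter and $\mu=2\kappa P(\Omega;\cdot)$. By \eqref{eq:lower}, $\Omega$ is a half-space whose boundary contains the origin.
\end{proof}

Define the excess of $u$ by
\[
Y(r)=\min_{|\nu|=1}\int_{B_r}X_\nu(u).
\]
In the situation of Lemma \ref{lem:blow}, formula \eqref{eq:X} gives
\[
r_j^{-2}\int_{B_{r_j}}X_{\nu'}(u)\to2\pi\kappa(1-\nu\cdot\nu')
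\]
uniformly over unit vectors $\nu'$. Thus $Y(r)=o(r^2)$, and the directions attaining $Y(r_j)$ converge to $\nu$.

\begin{lemma}\label{lem:flat}
After a rotation of the coordinates, the function $\psi=\Psi(u)-\kappa\sgn x_3$ and the excess density satisfy, for all $r\ge1$,
\begin{equation}\label{eq:flat}
\int_{B_r}X(u)\le Cr,\qquad\int_{B_r}|\psi|\le Cr^{5/2}.
\end{equation}
\end{lemma}

\begin{proof}
In Appendix \ref{app} we prove that there is $\theta\in(0,1)$ with $Y(\theta r)\le\theta^3Y(r)+Cr$ for all large $r$. Iterating gives $Y(r)\le\theta^{3j}Y(\theta^{-j}r)+Cr$ for every $j$, with $C$ independent of $j$. Since $Y(r)=o(r^2)$, we conclude that $Y(r)\le Cr$.

Let $\nu_r$ attain $Y(r)$. By \eqref{eq:lower} and Lemma \ref{lem:elem}(a), $\int_{B_r}W(u)\ge cr^2$ for large $r$. Then \eqref{eq:tri} gives $|\nu_{2r}-\nu_r|\le Cr^{-1/2}$. So $\nu_{2^j}$ converges at this rate to a unit vector, which we rotate to $\ez$. Using \eqref{eq:tri} again, we get the first bound in \eqref{eq:flat}.

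For the second, let $Z_r=\D_r\times(-r,r)$, and let $\phi(t)$ be the mean of $\Psi(u)$ on $\D_r\times\{t\}$. The Poincar\'e inequality on discs gives
\[
\int_{Z_r}|\Psi(u)-\phi(x_3)|\le Cr\int_{Z_r}\sqrt{W(u)X(u)}\le Cr^{5/2}.
\]
With \eqref{eq:W}, this implies $\int(\kappa-|\phi|)\le Cr^{1/2}$. Also $\int(\phi')_-\le C/r$, by Lemma \ref{lem:elem}(a). For large $r$, Lemma \ref{lem:elem}(e) therefore provides $t_r\in[-r,r]$ with
\[
\int_{Z_r}|\Psi(u)-\kappa\sgn(x_3-t_r)|\le Cr^{5/2}.
\]
Lemma \ref{lem:blow} shows that $t_r=o(r)$. Comparing this estimate at $r$ and $2r$ gives $|t_{2r}-t_r|\le Cr^{1/2}$. Summing over dyadic radii, we find $|t_r|\le Cr^{1/2}$ for those radii, and the claim follows.
\end{proof}

We now translate the interface. For a function or tensor $f$, write
\[
D_hf(x)=f(x+h\ez)+f(x-h\ez)-2f(x),
\]
and set
\[
I(h)=\int_{\R^3}\Big(\tfrac12(D_hA)(\nabla u,\nabla u)+(D_hb)\,W(u)\Big).
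\]
The integral converges absolutely by Lemma \ref{lem:dens}(a), since $|D_hA|+|D_hb|\le Ch^2|x|^{-2-\tau}$ for $h\geq 1$ and $|x|\ge2h$.

\begin{lemma}\label{lem:trans}
We have $I(h)\ge-2C_0$ for all $h\ge1$, and
\[
I(h)=-16\pi\kappa\,mh+o(h)\quad\text{as } h\to\infty.
\]
\end{lemma}

\begin{proof}
Fix $h$ and let $R$ be much larger. Choose a smooth $\zeta$ with values in $[0,1]$, equal to $1$ on $B_R$ and to $0$ outside $B_{R^2}$, with $|\nabla\zeta|\le C/(|x|\log R)$. For $|t|\le h$, the map $\Phi_t(x)=x+t\zeta(x)\ez$ is a diffeomorphism. By \eqref{eq:almost} applied to $u\circ\Phi_{\pm h}^{-1}$ and a change of variables,
\[
\int_{B_{R^2}}\big(e_{\Phi_h^*g}(u)+e_{\Phi_{-h}^*g}(u)-2e_g(u)\big)\ge-2C_0 .
\]
On $B_R$ the integrand is that of $I(h)$. Outside $B_R$,
\[
\big|\partial_t^2e_{\Phi_t^*g}(u)\big|\le C\big(|\nabla\zeta|^2+|x|^{-2-\tau}\big)e(u).
\]
By Lemma \ref{lem:dens}(a), this region contributes at most $Ch^2(1/\log R+R^{-\tau})$ in absolute value. Letting $R\to\infty$ proves the first assertion.

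We prove the second in three steps. First, Lemma \ref{lem:elem}(b) gives
\[
\Big|I(h)-\int D_hk\;\partial_3\Psi(u)\Big|\le C\int(|D_hA|+|D_hb|)\sqrt{e(u)X(u)}.
\]
On $B_{2h}$, the weight on the right is bounded by a sum of terms $C\jp{x-y}^{-\tau}$ with $y\in\{0,\pm h\ez\}$. By Cauchy--Schwarz, \eqref{eq:weight} and \eqref{eq:flat}, this ball contributes at most $Ch^{3/2-\tau}$. A shell $B_{2s}\setminus B_s$ with $s\ge2h$ contributes at most $Ch^2s^{-1/2-\tau}$. The total is $O(h^{3/2-\tau})$.

Second, integration by parts gives
\[
\int D_hk\;\partial_3\Psi(u)-2\kappa\int_{\{x_3=0\}}D_hk=-\int\psi\,D_h\partial_3k .
\]
There is no term at infinity, by \eqref{eq:flat}. For $|x|\ge2h$ we have $|D_h\partial_3k|\le Ch|x|^{-2-\tau}$. So a shell $B_{2s}\setminus B_s$ with $s\ge2h$ contributes at most $Chs^{1/2-\tau}$. As $\tau>1/2$, these terms sum over dyadic $s$ to $O(h^{3/2-\tau})$. On $B_{2h}$, apply Lemma \ref{lem:elem}(d) to $\psi$ times a cut-off that equals $1$ on $B_{2h}$ and is supported in $B_{4h}$. For $y\in\{0,\pm h\ez\}$ this gives
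\begin{align*}
\int_{B_{2h}}\jp{x-y}^{-1-\tau}|\psi|&\le C\int_{B_{4h}}\jp{x-y}^{-\tau}\sqrt{W(u)X(u)}+Ch^{-1-\tau}\int_{B_{4h}}|\psi|\\
&\le Ch^{3/2-\tau}.
\end{align*}

Third, the decay of $k-p/2$ gives $\int_{\{x_3=0\}}|D_h(k-p/2)|\le Ch^{2-2\tau}$. Taylor's formula and Lemma \ref{lem:mass} give
\[
\int_{\{x_3=0\}}D_hp=\int_{\R^3}(h-|x_3|)_+\,\partial_3^2p=-\int_{\R^3}(h-|x_3|)_+\,S=-16\pi mh+o(h),
\]
where the last step is dominated convergence. Both $h^{3/2-\tau}$ and $h^{2-2\tau}$ are $o(h)$, so the three steps prove the expansion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
If $m>0$, the two assertions of Lemma \ref{lem:trans} contradict each other for large $h$. Hence $u$ has finite energy. Since $\nabla u$ is bounded, $W(u)\to0$ at infinity. The end is connected, so $u$ converges to some $\iota\in\{\pm1\}$.

Suppose now that $u$ is a minimizer on the whole manifold. Replace it by $\iota$ inside the coordinate sphere of radius $r$, and interpolate across $B_{r+1}\setminus B_r$. There $|u-\iota|^2\le CW(u)$ when $r$ is large. By Lemma \ref{lem:elem}(c), the energy of $u$ inside that sphere is at most $C\int_{B_{r+1}\setminus B_r}e(u)$. This tends to zero, so $u\equiv\iota$.
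\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rig}]
By Theorem \ref{thm:pos} the mass is not positive. By Theorem \ref{thm:PMT} the manifold is $\R^3$. The description of $u$ is Savin's theorem \cite{Sav09}, quoted in the Introduction.
\end{proof}

\begin{remark}\label{rem:zero}
Euclidean space has zero mass and carries the minimizers $q(x\cdot\nu)$. In contrast, let $g=\varphi^4\delta$ on $\R^3$, where $\varphi-1$ is non-negative, compactly supported and not identically zero. The mass is again zero, but there is no non-constant minimizer.

Indeed, such a minimizer $u$ would have infinite energy, by the preceding proof, and \eqref{eq:almost} would hold with $C_0=0$. So $0\le I(h)=J(h)+J(-h)-2J(0)$, where
\[
J(t)=\int\Big(\tfrac12A(x+t\ez)(\nabla u,\nabla u)+b(x+t\ez)W(u)\Big).
\]
The strong maximum principle gives $|u|<1$, hence $J(0)>0$. By Lemmata \ref{lem:dens}(b), \ref{lem:blow} and \ref{lem:flat}, the energy of $u$ in $B_{r/4}(\pm r\ez)$ stays bounded as $r\to\infty$. Therefore $\int_{7r/8}^{9r/8}(J(h)+J(-h))\,dh$ stays bounded, which is a contradiction.
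\end{remark}

\subsection{The proof for negative mass}\label{sec:neg}

Assume that $m<0$, and rotate the coordinates so that $\nu=\ez$. We construct two families of surfaces, above and below the compact part of $M$, whose mean curvature vectors point toward the region between them. Negative mass is what keeps the two families apart at infinity. Put
\[
\beta=\tau-\tfrac12,\qquad\varrho=(h^2+|x'|^2)^{1/2}.
\]

\begin{lemma}\label{lem:surf}
There are $h_0>0$ and functions $f_h\in C^\infty(\R^2)$, for $|h|\ge h_0$, depending continuously on $h$, such that:
\begin{enumerate}
\item[(a)] $|f_h-h|+\varrho|\nabla f_h|+\varrho^2|\nabla^2f_h|\le C\varrho^{1-\tau}$;
\item[(b)] the mean curvature $H_h$ of the graph $\Gamma_h$ of $f_h$, defined as the $g$-divergence of the upward unit normal, satisfies $\sgn(h)H_h\ge\frac12\varrho^{-2-\beta}$;
\item[(c)] $f_h>f_{h'}$ whenever $h\ge h_0$ and $h'\le-h_0$.
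\end{enumerate}
\end{lemma}

\begin{proof}
For a function $G$ on $\R^2$, let
\[
N[G](x')=\frac1{2\pi}\int\big(\log|x'-y|-\log|y|\big)G(y)\,dy .
\]
Set $F_h=F(\cdot,h)-\sgn(h)\varrho^{-2-\beta}$ and $f_h=h+N[F_h]$. Then $\Delta f_h=F_h$, $f_h(0)=h$, and $|F_h|+\varrho|\nabla F_h|\le C\varrho^{-1-\tau}$. As $0<\tau<1$,
\[
|\nabla f_h(x')|\le C\int\frac{(h^2+|y|^2)^{-(1+\tau)/2}}{|x'-y|}\,dy\le C\varrho^{-\tau}.
\]
Integration and interior Schauder estimates give the rest of (a).

For $h_0$ large, $|x|$ is comparable to $\varrho$ on $\Gamma_h$, so $\Gamma_h$ lies in the end. Expanding the mean curvature of a graph to first order, we get
\begin{align*}
H_h&=-\Delta f_h+F(x',f_h)+O\big((|\sigma|+|\nabla f_h|)(|\partial\sigma|+|\nabla^2f_h|)\big)\\
&=\sgn(h)\varrho^{-2-\beta}+O(\varrho^{-1-2\tau}).
\end{align*}
This proves (b), because $2+\beta<1+2\tau$.

For (c), let $G_h=F_h-F(\cdot,0)$ and $\alpha(h)=\frac1{2\pi}\int G_h$. By Lemma \ref{lem:mass},
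\[
\alpha(h)=-\frac1{4\pi}\int_0^h\Big(\int_{\{x_3=t\}}S\Big)dt+O(|h|^{-\beta}).
\]
So the limits $\alpha(\pm\infty)$ exist, and $\alpha(+\infty)-\alpha(-\infty)=-4m>0$. The decay of $F$ and $\partial_3F$ shows that
\[
|G_h(y)|\le C|h|^{-1-\tau}\min\big\{|y/h|^{-1-\tau},|y/h|^{-2-\beta}\big\}.
\]
After rescaling by $|h|$, this bound yields
\[
N[G_h](x')=\alpha(h)\log_+|x'/h|+O(|h|^{1-\tau})
\]
uniformly on $\R^2$. Let $\alpha_*$ be the average of $\alpha(\pm\infty)$, and put $f_*=N[F(\cdot,0)]+\alpha_*\log_+|x'|$. Then
\[
f_h-f_*=h+(\alpha(h)-\alpha_*)\log_+|x'/h|+O(|h|^{1-\tau}).
\]
For large $|h|$, the coefficient $\alpha(h)-\alpha_*$ has the sign of $h$. Hence $\sgn(h)(f_h-f_*)\ge|h|/2$, which gives (c).
\end{proof}

Each $\Gamma_h$ separates $M$. Let $d_h$ be the signed $g$-distance to it, positive on the upper side. By Lemma \ref{lem:surf}(c),
\begin{equation}\label{eq:order}
d_h\le d_{h'}\qquad\text{for } h\ge h_0,\ h'\le-h_0 .
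\end{equation}
Extend $|x|$ from the far end to a smooth positive function $\mathsf r$ on $M$. Set $\mathsf r_h=(h^2+\mathsf r^2)^{1/2}$ and $\lambda_h=\mathsf r_h^{-4}$.

\begin{lemma}\label{lem:barr}
If $h_0$ is large enough, there are functions $v_h\in C^2(M)$, for $|h|\ge h_0$, depending continuously on $h$, such that
\[
\tfrac12\lambda_h\le\sgn(h)\big(q(d_h)-v_h\big)\le2\lambda_h,\qquad\sgn(h)\big(\Delta_gv_h-W'(v_h)\big)>0 .
\]
On any given compact set, $v_h=-\sgn(h)(1+\lambda_h)$ once $|h|$ is large.
\end{lemma}

\begin{proof}
Fix a large number $L$, and let $\mathcal T=\{|d_h|\le2L\log\mathsf r_h\}$. At scale $\varrho$ around any point of $\Gamma_h$, the metric is $C^2$-close to a flat one and $\Gamma_h$ is $C^2$-close to a plane. Thus $d_h$ is smooth in a neighbourhood of $\mathcal T$ when $h_0$ is large. The ambient curvature and the squared second fundamental form of $\Gamma_h$ are $O(\mathsf r_h^{-2-\tau})$ there. By the Riccati equation, $\Delta_gd_h$ differs from $H_h$ at the nearest point of $\Gamma_h$ by $O(\mathsf r_h^{-2-\tau}\log\mathsf r_h)$. Since $\beta<\tau$, we get
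\[
c\,\mathsf r_h^{-2-\beta}\le\sgn(h)\Delta_gd_h\le C\quad\text{on }\mathcal T .
\]

Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
\[
\tilde q=\sgn d_h+\zeta\Big(\frac{d_h}{L\log\mathsf r_h}\Big)\big(q(d_h)-\sgn d_h\big),\qquad v_h=\tilde q-\sgn(h)\lambda_h .
\]
Because $q$ converges exponentially, $L$ can be chosen so that
\[
\tilde q=q(d_h)+O(\mathsf r_h^{-6}),\qquad\Delta_g\tilde q-W'(\tilde q)=\mathbf 1_{\mathcal T}\,q'(d_h)\Delta_gd_h+O(\mathsf r_h^{-6}).
\]
Also $\Delta_g\lambda_h=O(\mathsf r_h^{-6})$. Consequently
\[
\sgn(h)\big(\Delta_gv_h-W'(v_h)\big)\ge c\,\mathbf 1_{\mathcal T}\,q'(d_h)\,\mathsf r_h^{-2-\beta}+W''(\tilde q)\,\mathsf r_h^{-4}-C\mathsf r_h^{-6}.
\]
There is a fixed $d_*$ such that $W''(\tilde q)\ge c$ wherever $|d_h|\ge d_*$, and there the second term dominates the third. Where $|d_h|\le d_*$, the first term dominates both others. This proves the differential inequality. The remaining assertions follow from the definition, since $-\sgn(h)d_h\ge c|h|$ on a fixed compact set when $|h|$ is large.
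\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Let $w=q(\sup_{h\ge h_0}d_h)$. This function is Lipschitz. By \eqref{eq:order} and Lemma \ref{lem:barr},
\[
v_h<w<v_{h'}\qquad\text{for all } h\ge h_0,\ h'\le-h_0 .
\]
Exhaust $M$ by smooth bounded domains $U_j$. Let $u_j:\overline U_j\to[-1,1]$ minimize the energy with boundary values $w$. It is continuous up to the boundary.

For large $h$ we have $v_h<-1\le u_j$ on $\overline U_j$. Now decrease $h$ to $h_0$. The function $v_h$ cannot touch $u_j$ on the boundary, because $v_h<w$. It cannot touch $u_j$ from below at an interior point, because it is a strict subsolution. Thus $v_{h_0}<u_j$, and in the same way $u_j<v_{-h_0}$.

By interior estimates, a subsequence of $(u_j)$ converges in $C^2_{loc}$. The limit $u$ is a minimizer on $M$ with $v_{h_0}\le u\le v_{-h_0}$. By Lemmata \ref{lem:surf}(a) and \ref{lem:barr}, both $v_{\pm h_0}(rx)$ converge to $\sgn x_3$, locally uniformly in $\{x_3\ne0\}$. Hence so does $u(rx)$.
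\end{proof}

\appendix

\section{Decay of the excess}\label{app}

We prove the estimate used in Lemma \ref{lem:flat}. The function $u$ is as in Section \ref{sec:pos} and has infinite energy.

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,\frac18)$ and $C$ such that $Y(\theta r)\le\theta^3Y(r)+Cr$ for all large $r$.
\end{lemma}

Let $\eta\in(0,\frac1{100})$ be a parameter to be fixed at the end, and let $r$ be large depending on $\eta$. Constants $C_\eta$ may depend on $\eta$, while constants $C$ do not. Write $Y=Y(r)$, recall that $Y=o(r^2)$, and rotate the coordinates so that $\ez$ attains $Y$. All bounds on $A$, $b$ and $k$ are uniform under rotations.

\subsection{A competitor with harmonic interface}

We first claim that
\begin{equation}\label{eq:clear}
\int_{B_r\cap\{|x_3|\ge\eta r\}}\big(e(u)+|\Psi(u)-\kappa\sgn x_3|\big)\le C_\eta .
\end{equation}
Cover this region by $C_\eta$ balls of radius $\eta r/8$ centered in it. By Lemma \ref{lem:blow} and the observation following it, each doubled ball has energy $o(r^2)$. By Lemma \ref{lem:dens}(b), each ball has energy at most $C_1$. In each ball, the coarea formula then gives a level $t\in(-\frac12,\frac12)$ of bounded area. By the relative isoperimetric inequality, one side of this level has bounded volume. The $L^1$ convergence in Lemma \ref{lem:blow} shows that this is the side where $(u-t)x_3<0$. Using \eqref{eq:W} on the other side proves \eqref{eq:clear}.

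For $x'\in\D_{r/2}$, define
\[
\bar X(x')=\int_{-r/2}^{r/2}X(u)\,dx_3,\qquad w(x')=-\frac1{2\kappa}\int_{-r/2}^{r/2}\Psi(u)\,dx_3 .
\]
By \eqref{eq:X} and Lemma \ref{lem:elem}(a),
\begin{equation}\label{eq:lines}
\begin{gathered}
\int_{-r/2}^{r/2}e(u)\,dx_3\le2\kappa+\bar X,\qquad|\nabla w|\le C(\bar X^{1/2}+\bar X),\\
\int_{-r/2}^{r/2}W(u)\,dx_3\le\kappa+C(\bar X^{1/2}+\bar X).
\end{gathered}
\end{equation}
By averaging, we can choose $\rho\in[r/4,r/2]$ such that
\begin{equation}\label{eq:rho}
\begin{gathered}
\int_{\partial\D_\rho}\bar X+\int_{\D_\rho\setminus\D_{\rho-1}}\bar X\le\frac{CY}r,\\
\int_{\partial\D_\rho}\int_{\eta r\le|x_3|\le r/2}|\Psi(u)-\kappa\sgn x_3|\le C_\eta .
\end{gathered}
\end{equation}
On $\partial\D_\rho$ the oscillation of $w$ is at most $C(Y^{1/2}+Y/r)=o(r)$, and the mean of $|w|$ is at most $\eta r+1$. Hence $|w|\le2\eta r$ on this circle.

Let $\mathcal G\subset\partial\D_\rho$ be the closed set where the uncentered maximal function of $\bar X|_{\partial\D_\rho}$ is at most $\kappa$. Its complement has length at most $CY/r=o(r)$. Define $f$ on the circle to equal $w$ on $\mathcal G$ and to be affine on each complementary arc. By \eqref{eq:lines}, the tangential derivative $\dot f$ is bounded by $C$ on those arcs, and by $C\bar X^{1/2}$ almost everywhere on $\mathcal G$. Thus $f$ is Lipschitz and $\int_{\partial\D_\rho}|\dot f|^2\le CY/r$.

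Extend $f$ harmonically to $\D_\rho$, so that $|f|\le2\eta r$, and put $f_\eta(x')=f((1-\eta)x')$. Fourier series and interior estimates give
\begin{equation}\label{eq:harm}
\begin{gathered}
\sup_{s<\rho}\int_{\partial\D_s}|\nabla f|^2\le\frac{CY}r,\qquad\int_{\D_\rho}|\nabla f-\nabla f_\eta|^2\le C\eta Y,\\
\sup_{\D_\rho}|\nabla f_\eta|^2\le\frac{C_\eta Y}{r^2},\qquad\sup_{\D_{\rho/2}}\big(|\nabla f|^2+r^2|\nabla^2f|^2\big)\le\frac{CY}{r^2}.
\end{gathered}
\end{equation}
For the second bound, use $(1-(1-\eta)^n)^2\le n\eta$ on the $n$-th mode.

On the cylinder $Z=\D_\rho\times(-r/2,r/2)\subset B_r$, define
\[
v_0=q(x_3-f(x')),\qquad v=u+\zeta(v_0-u),\qquad\zeta=\min\{1,\operatorname{dist}(\cdot,\partial Z)\}.
\]
Then $v=u$ on $\partial Z$, and for every $\xi$
\begin{equation}\label{eq:v0}
X_\xi(v_0)=W(v_0)\,\big|(-\nabla f,1)-\xi\big|^2 .
\end{equation}
We claim that the collar $\mathcal N=Z\cap\{\zeta<1\}$ satisfies
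\begin{equation}\label{eq:collar}
\int_{\mathcal N}e(v)\le C\eta Y+C_\eta r .
\end{equation}
By Lemma \ref{lem:elem}(c), it suffices to bound the integral of $e(u)+e(v_0)+|u-v_0|^2$ over $\mathcal N$.

The top and bottom of the collar contribute at most $C_\eta$, by \eqref{eq:clear} and the exponential convergence of $q$. On the lateral part, the energies of $u$ and $v_0$ are at most $Cr$, by \eqref{eq:lines}, \eqref{eq:rho} and \eqref{eq:harm}. Integrating along radial segments and using \eqref{eq:W}, it remains to bound the integral of $|\Psi(u)-\Psi(v_0)|$ over $\partial\D_\rho\times(-r/2,r/2)$.

On a vertical line over $\mathcal G$ we have $\bar X\le\kappa$. By Lemma \ref{lem:elem}(a) and (e), together with \eqref{eq:W} and \eqref{eq:lines}, there is $t$ such that
\[
\int|\Psi(u)-\kappa\sgn(x_3-t)|\,dx_3\le C .
\]
This forces $|t-w|\le C$. Since $f=w$ on $\mathcal G$, each such line contributes at most $C$, for a total of $Cr$. The other lines form a set of length at most $CY/r$. By \eqref{eq:rho} and the bound $|f|\le2\eta r$, they contribute at most $C(\eta r+1)Y/r+C_\eta$. This proves \eqref{eq:collar}.

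\subsection{From the comparison to decay}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
We first remove the metric from \eqref{eq:almost}. By \eqref{eq:harm}, \eqref{eq:v0} and \eqref{eq:collar},
\[
\int_ZX(v)\le CY+C_\eta r,\qquad\int_Z\jp{x}^{-2\tau}e(v)\le Cr^{2-2\tau}.
\]
For the second bound, note that the energy of $v_0$ on each vertical line over $\D_{\rho/2}$ is bounded, and that $\int_Ze(v)\le Cr^2$. The same two bounds hold for $u$, by the definition of $Y$ and \eqref{eq:weight}. Cauchy--Schwarz gives
\[
Q:=\int_Z\jp{x}^{-\tau}\Big(\sqrt{e(u)X(u)}+\sqrt{e(v)X(v)}\Big)\le Cr^{1-\tau}(Y+C_\eta r)^{1/2}.
\]
Since $2-2\tau<1$, it follows that $Q\le\eta Y+C_\eta r$.

The function $\Psi(u)-\Psi(v)$ vanishes on $\partial Z$. Integrating by parts and using Lemma \ref{lem:elem}(d) and (a), we find
\[
\Big|\int_Zk\,\partial_3\big(\Psi(u)-\Psi(v)\big)\Big|\le C\int_Z\jp{x}^{-1-\tau}|\Psi(u)-\Psi(v)|\le CQ .
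\]
With Lemma \ref{lem:elem}(b) and \eqref{eq:almost}, this yields
\begin{equation}\label{eq:eucl}
\int_Z\big(e(u)-e(v)\big)\le C_0+CQ\le C\eta Y+C_\eta r .
\end{equation}

The vector field $\xi=(-\nabla f_\eta,1)$ is divergence free, so $\int_Z\xi\cdot\nabla(\Psi(u)-\Psi(v))=0$. By \eqref{eq:X},
\[
\int_ZX_\xi(u)=\int_ZX_\xi(v)+\int_Z\big(e(u)-e(v)\big)+\int_Z|\nabla f_\eta|^2\big(W(u)-W(v)\big).
\]
For large $r$ we have $|\xi|\le2$. The first term on the right is then at most $C\eta Y+C_\eta r$, by \eqref{eq:harm}, \eqref{eq:v0} and \eqref{eq:collar}. The second is bounded in \eqref{eq:eucl}. For the third, note that $\int W(v)\,dx_3\ge\kappa-Ce^{-cr}$ over $\D_{\rho-1}$. By \eqref{eq:lines} and \eqref{eq:harm}, the third term is therefore at most
\[
\frac{C_\eta Y}{r^2}\big(rY^{1/2}+Y+r\big),
\]
which is at most $\eta Y$ for large $r$. We have shown that
\[
\int_ZX_\xi(u)\le C\eta Y+C_\eta r .
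\]

Finally, let $\nu=\xi(0)/|\xi(0)|$ and $\theta<1/8$. On $B_{\theta r}$, \eqref{eq:harm} gives
\[
|\xi-\nu|^2\le C\theta^2\frac Y{r^2}+C\frac{Y^2}{r^4}.
\]
Also $\int_{B_{\theta r}}W(u)\le C\theta^2r^2$ once $\theta r\geq 2$. By \eqref{eq:tri},
\[
Y(\theta r)\le\int_{B_{\theta r}}X_\nu(u)\le C\Big(\eta+\theta^4+\frac Y{r^2}\Big)Y+C_\eta r .
\]
Choose $\theta$ with $C\theta^4\le\theta^3/3$, and then $\eta$ with $C\eta\le\theta^3/3$. Since $Y=o(r^2)$, the lemma follows.
\end{proof}

\end{document}
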